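\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Mass concentration at the first blowup time]{The aggregation equation with power-law kernels: mass concentration at the first blowup time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the aggregation equation $u_t+\Div(uv)=0$, $v=-\nabla K*u$ in $\bR^d$, $d\ge2$, with $\nabla K(x)=x|x|^{\alpha-2}$ and $2-d<\alpha<2$. We prove that there is a smooth compactly supported solution which collapses to a single Dirac mass at its first blowup time if and only if $\alpha\ge 3-d$. This range contains $K(x)=|x|$ in every dimension. The solutions we construct approach a first-kind similarity solution supported on a sphere of suitable dimension. For $\alpha<3-d$ we show, with no symmetry assumption, that blowup is of type I in the critical Morrey norm, and that any Dirac mass present at the first blowup time is formed with one explicit profile. Finally, radially symmetric solutions concentrate no mass at the first blowup time when $\alpha\ge4-d$, and this threshold is sharp.
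\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the first singularity of solutions to the aggregation equation
\begin{equation}\label{Agg}
u_t+\Div(uv)=0,\quad v=-\nabla K*u,\quad u(0,\cdot)=u_0
\end{equation}
in $\bR^d$, $d\ge2$. The unknown $u$ is a probability density, and
\begin{equation}\label{range}
K(x)=|x|^\alpha/\alpha,\quad 2-d<\alpha<2,
\end{equation}
with $K(x)=\log|x|$ if $\alpha=0$. Such equations model swarms and granular media \cite{ME,CMV}, and $K(x)=|x|$ is the basic example from biology. The problem is locally well posed in $L_p$ for $p>p_*:=d/(d+\alpha-2)$ \cite{BLR}, and smooth compactly supported solutions blow up in finite time \cite{BCL}. Suitably singular data produce a Dirac mass at once \cite{BLR,D1,BGL}. For $\alpha\ge1$, every compactly supported measure-valued solution ends as a single Dirac mass \cite{CDFLS}.

These results do not say whether a Dirac mass can be present already at the first blowup time of a smooth solution. In the radially symmetric simulations of Huang and Bertozzi \cite{HB1,HB2} it is not: the blowup is self-similar of the second kind, and the core carries no mass. The alternative is a blowup modelled on a first-kind, that is, mass-conserving, similarity solution. Radially symmetric solutions of this type were studied by Bertozzi, Carrillo and Laurent \cite{BCL} and by Dong \cite{D1,D2}. For $\alpha\ge4-d$ they consist of a uniform shell and a central point mass. For $\alpha<4-d$ there are also solutions with several shells, and Dong \cite{D2} asked whether these describe the asymptotics of actual blowup solutions. At the Newtonian endpoint $\alpha=2-d$ a uniform ball collapses to a point \cite[Example 5.1]{D2}. To our knowledge, in the range \eqref{range} no smooth solution was known to concentrate mass at its first blowup time.

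We show that such solutions exist, and we find the exact range of total collapse: \emph{some smooth compactly supported solution converges to a single Dirac mass at its first blowup time if and only if $\alpha\ge3-d$} (Theorem \ref{thm5.2}). For $\alpha\ge3-d$, the collapse follows a first-kind similarity solution carried by a sphere of dimension $\lceil 2-\alpha\rceil$. The appearance of a Dirac mass persists under small perturbations with the same symmetry, including a positive background density (Theorem \ref{thm2.1}). For $K(x)=|x|$ the sphere is a circle in every dimension, and in the plane an open set of radially symmetric data concentrates mass. On the other hand, for $\alpha\ge4-d$ no radially symmetric solution concentrates mass at its first blowup time (Theorem \ref{thm3.1}). This explains the numerical observation for $K(x)=|x|$ and $d\ge3$, and shows that it depends on the symmetry.

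For $\alpha<3-d$ our results hold for data of arbitrary shape. A compactly supported $L_p$ solution, $p>p_*$, which exists on $[0,T)$ satisfies
$$
\int_{|x-x_0|<r}u(t,x)\,dx\le \frac{Cr^{2-\alpha}}{T-t}
$$
with $C=C(d,\alpha)$ (Theorem \ref{thm4.1}). Any Dirac mass present at time $T$ is formed with the profile of one explicit similarity solution, whose density is unbounded. That solution is the only one with Lipschitz velocity which collapses totally (Theorem \ref{thm5.1}). We do not decide whether, for $\alpha<3-d$, a proper part of the mass of a bounded solution can concentrate with this profile.

The construction rests on the choice of the dimension of the sphere. It is small enough for a thin tube around the sphere to become relatively thinner as it shrinks, and large enough for the tube to keep a positive thickness until it reaches the center. The first condition is a counterpart of the stability of shells against fattening studied by Balagu\'e, Carrillo, Laurent and Raoul \cite{BCLR}, where the exponent $3-d$ also appears. The main new ingredient for $\alpha<3-d$ is a Riccati inequality for the Riesz energy of an arbitrary part of the solution (Lemma \ref{lem4.2}). We obtain it from the Caffarelli--Silvestre extension \cite{CS} and its stress tensor, which Duerinckx \cite{Du} and Serfaty \cite{Se} used for mean-field limits. For our velocity field the indefinite terms cancel exactly. The remaining positive term is bounded below by the flatness coefficients of Jones \cite{Jo} and David and Semmes \cite{DS}. That measures of codimension less than one cannot be flat is also exploited, for a different purpose, in \cite{JNRT}. The explicit profile is known from the study of repulsive-attractive equilibria \cite{CH}. Carrillo and Shu \cite{CSh} proved symmetry and uniqueness results for equilibria whose potential has a continuous, nonnegative Hessian on the support. Our blowup limits are not known in advance to have this regularity, and we classify them by balayage (Lemma \ref{lem5.3}).

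We close this section with notation and basic facts. Put
$$
s=2-\alpha\in(0,d),\quad a=d-s,
$$
so that $\nabla K(x)=x|x|^{-s}$ and $p_*=d/a$. The open ball with center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$ and $\alpha$. For a measure $\mu$ we write
$$
v[\mu]=-\nabla K*\mu,\quad I\mu=|x|^{-s}*\mu,\quad E(\mu)=\int I\mu\,d\mu .
$$
Then $\Div v[\mu]=-aI\mu$ and $|\nabla v[\mu]|\le CI\mu$. The push-forward of $\mu$ by a map $X$ is $X^\#\mu$.

\begin{definition}
Let $T<\infty$. A weakly continuous family $(\mu_t)_{0\le t<T}$ of probability measures supported in a fixed ball is a \emph{regular solution} if $I\mu_t$ is bounded on $[0,T']\times\bR^d$ for every $T'<T$, and $\mu_t=X_t^\#\mu_0$, where $X_t$ is the flow of the Lipschitz field $v[\mu_t]$.
\end{definition}

Let $u_0\in L_p$, $p_*<p<\infty$, be a compactly supported probability density. By \cite{BLR} there is a unique $L_p$ solution $\mu_t=u(t,x)\,dx$, and it can be continued as long as its $L_p$ norm is bounded. Here $K$ may be cut off at large distances, since the convex hull of the support does not grow. We call the maximal time of existence $T$ the \emph{first blowup time}. It is finite: as in \cite{BCL}, the radius $\rho$ of the support about the center of mass satisfies $\rho'\le-2^{-s}\rho^{1-s}$. The solution is regular on $[0,T)$ by H\"older's inequality, and
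\begin{equation}\label{density}
u(t,X_t(x))=u_0(x)\exp\Big(a\int_0^t I\mu_\tau(X_\tau(x))\,d\tau\Big).
\end{equation}
Thus bounded data give solutions which are bounded for $t<T$, and $\|u(t)\|_{L_\infty}$ is unbounded as $t\to T$. Smooth data give solutions which are smooth on $[0,T)$. This follows from the usual transport estimates, because $D^2K$ is locally integrable, so that $\nabla v$ is as smooth as $u$.

For a regular solution and a test function $\varphi$, symmetrization gives
$$
\Big|\frac d{dt}\int\varphi\,d\mu_t\Big|\le C\|D^2\varphi\|_{L_\infty}\iint|x-y|^\alpha\,d\mu_t\,d\mu_t
=-C\|D^2\varphi\|_{L_\infty}\frac d{dt}\int|x|^2\,d\mu_t .
$$
Hence the weak limit $\mu_T=\lim_{t\to T}\mu_t$ exists.

\section{Collapse to a point when $\alpha\ge3-d$}

In this section $\alpha\in[3-d,2)$, and $k\in\{2,\dots,d\}$ is the integer with
$$
k-2<s\le k-1 .
$$
Write $x=(x',x'')\in\bR^k\times\bR^{d-k}$. We call a function \emph{symmetric} if it depends only on $|x'|$ and $x''$. By uniqueness, this property is preserved by \eqref{Agg}. Let
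$$
\Sigma=\{|x'|=1,\ x''=0\},\quad
b_0=2^{1-s}\,\frac{\Gamma(\frac{k+1-s}2)\,\Gamma(k-1)}{\Gamma(\frac{k-1}2)\,\Gamma(k-\frac s2)} .
$$

\begin{theorem}[Concentration at the first blowup time]\label{thm2.1}
There is $\epsilon_0=\epsilon_0(d,\alpha)\in(0,1/2)$ with the following property. Let $u_0=f+g$ be a probability density, where $f$ and $g$ are nonnegative, bounded, compactly supported and symmetric, and
$$
\supp f\subset\{\dist(x,\Sigma)\le\epsilon_0\},\quad \int(1+|x'|^{-s})g\,dx\le\epsilon_0 .
$$
Let $T$ be the first blowup time.

i) The measure $\mu_T$ has an atom of mass at least $\int f\,dx\ge1-\epsilon_0$.

ii) If $g=0$, then $\mu_T$ is the Dirac mass at the center of mass $\bar x$. Moreover, put $L(t)=(sb_0(T-t))^{1/s}$. As $t\to T$, the density $L^du(t,\bar x+Lx)$ converges weakly to the uniform probability measure on $\Sigma$, and its support lies within distance $O((T-t)^c)$ of $\Sigma$.
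\end{theorem}

\begin{remark}
For $K(x)=|x|$ we have $k=2$ and $L(t)=2(T-t)/\pi$. Since $|x'|^{-s}$ is locally integrable, the hypothesis holds on a nonempty $L_\infty$-open subset of the bounded symmetric probability densities supported in any given ball $B_\rho$, $\rho\ge2$. This set contains smooth densities which are positive throughout $B_\rho$. We make no claim about perturbations which break the symmetry.
\end{remark}

Let $\langle\cdot\rangle$ denote the average over $\omega$ in the unit sphere of $\bR^k$. For $\epsilon>0$ define
$$
A(\epsilon)=\Big\langle\frac1{(2-2\omega_1+\epsilon^2)^{s/2}}\Big\rangle,\quad
b(\epsilon)=\Big\langle\frac{1-\omega_1}{(2-2\omega_1+\epsilon^2)^{s/2}}\Big\rangle,\quad q=A-b .
$$
Put $\Lambda(\epsilon)=1$ if $s<k-1$, and $\Lambda(\epsilon)=\log(2+1/\epsilon)$ if $s=k-1$. Finally, let
$$
M=\max_{0\le\tau\le1}\tau^{s/2}\Big(1-\frac{s\tau}k\Big)=\frac2{s+2}\Big(\frac k{s+2}\Big)^{s/2}.
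$$

\begin{lemma}\label{lem2.3}
i) We have $|q|\le A\le C\Lambda$, and $b(\epsilon)=b_0+o(\epsilon)$ as $\epsilon\to0$.

ii) There is $\gamma>0$ such that $q(\epsilon)\ge sb_0/2+\gamma\Lambda(\epsilon)$ for small $\epsilon$.

iii) We have $M<b_0$.
\end{lemma}

\begin{proof}
With $\vartheta=|e_1-\omega|$ we have $2-2\omega_1=\vartheta^2$, and near $e_1$ the surface measure is comparable to $\vartheta^{k-2}\,d\vartheta$. Hence $A\le C\Lambda$, and $A\ge c\Lambda$ for small $\epsilon$. The variable $(1-\omega_1)/2$ has the Beta distribution with both parameters $(k-1)/2$, which gives $b(0)=b_0$. Since $|b'(\epsilon)|\le s\epsilon A(\epsilon)/2$, we obtain i), and also ii) in the case $s=k-1$. If $s<k-1$, the Beta distribution gives
$$
A(0)=b_0\,\frac{k-1-s/2}{k-1-s},\quad q(0)=\frac{sb_0}{2(k-1-s)}>\frac{sb_0}2,
$$
because $k-1-s<1$. This proves ii).

For iii), regard $b_0$ and $M$ as functions of $s\in[k-2,k-1]$. Both equal $2/k$ at $s=k-2$, by the duplication formula. For $s>k-2$,
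$$
(\log M)'=-\frac12+\frac12\log\frac k{s+2}<-\frac12 .
$$
By H\"older's inequality $\log b_0$ is convex. With $\Psi=\Gamma'/\Gamma$, its derivative at $s=k-2$ is
$$
-\log2+\tfrac12\big(\Psi(k/2+1)-\Psi(3/2)\big)\ge-\log2+\tfrac12\big(\Psi(2)-\Psi(3/2)\big)=-\tfrac12 .
$$
Hence $b_0>M$ for $s>k-2$.
\end{proof}

A symmetric measure is a superposition of the uniform probability measures $\sigma_y$ on the spheres $\{|\xi'|=|y'|,\ \xi''=y''\}$. Given $x$ and $y$, write $r=|x'|$ and $\rho=|y'|$. For $r,\rho>0$ put
$$
\epsilon^2=\frac{(r-\rho)^2+|x''-y''|^2}{r\rho},\quad G(x,y)=-\frac{v[\sigma_y](x)'\cdot x'}{r^2}.
$$
Along a trajectory of a symmetric solution, $(\log r)'=-\int G(x,y)\,d\mu_t(y)$. The squared distance from $(re_1,x'')$ to $(\rho\omega,y'')$ is $r\rho(2-2\omega_1+\epsilon^2)$. Therefore
\begin{gather}
G(x,y)=(r\rho)^{-s/2}\big(b(\epsilon)+(1-\rho/r)q(\epsilon)\big),\label{G}\\
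I\sigma_y(x)=(r\rho)^{-s/2}A(\epsilon),\quad v[\sigma_y](x)''=-I\sigma_y(x)\,(x''-y'').\label{vert}
\end{gather}

\begin{lemma}\label{lem2.4}
i) We have $0\le G\le C\max(r,\rho)^{-s}$, and $G\le M(\rho-r)^{-s}$ if $r<\rho$.

ii) We have $I\sigma_y(x)\le C\rho^{-s}\log(2+\rho/|r-\rho|)$.

iii) If $x_i'=r_ie_1$ with $r_i\in[1,2]$, $i=1,2$, and $|x_1-x_2|\le\ell\le1$, then
$$
|v[\sigma_y](x_1)-v[\sigma_y](x_2)|\le C\ell\Lambda(\ell).
$$
\end{lemma}

\begin{proof}
By the divergence theorem in the $k$-dimensional ball $\{|\xi'|<r,\ \xi''=x''\}$, $G(x,y)$ is the average over this ball of
$$
|\xi-y|^{-s}\Big(1-\frac sk\,\frac{|\xi'-y'|^2}{|\xi-y|^2}\Big).
$$
This function lies between $0$ and $M|\xi'-y'|^{-s}$. Since $s<k$, i) follows.

If $r/\rho\in[1/2,2]$, ii) follows from \eqref{vert} and Lemma \ref{lem2.3} i). Otherwise $x$ is at distance at least $\rho/2$ from $\supp\sigma_y$, and ii) is clear.

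In the same way, on the segment from $x_1$ to $x_2$ we have $|\nabla v[\sigma_y](x)|\le CI\sigma_y(x)\le C\Lambda(|x-(\rho e_1,y'')|)$. Integrating along the segment gives iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.1}]
Let $\mu_t^f$ and $\mu_t^g$ be the push-forwards of $f$ and $g$ by $X_t$, let $m=\int f\,dx$, and put $S_t=X_t(\supp f)$. Let $R(t)$ and $R(t)e^{\lambda(t)}$ be the minimum and the maximum of $|x'|$ on $S_t$. Let $R(t)\eta(t)$ be the diameter of $\{x'':x\in S_t\}$, so that $\eta=0$ if $k=d$. Fix $\theta\in(0,1)$ with $M(1-\theta)^{-s}<b_0$, and define
$$
W=\lambda+\eta,\quad Y=\int\max\{R/|y'|,1/\theta\}^s\,d\mu_t^g(y).
$$
For $t<T$ the flow is bi-Lipschitz and preserves $\{x'=0\}$. Hence $R>0$, and $Y$ is finite and continuous. The functions $R$, $\lambda$ and $\eta$ are locally Lipschitz, and for a.e. $t$ their derivatives can be computed along trajectories which realize the extrema. Note that $1-m\le Y$ and $W(0)+Y(0)\le C\epsilon_0$.

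\emph{Step 1: the tube stays thin.} We claim that, as long as $W+Y$ is sufficiently small,
\begin{equation}\label{odes}
(R^s)'=-s\big(b_0+O(W^{1/2}+Y)\big),\quad W'\le-cR^{-s}W,
\end{equation}
and $Y$ is non-increasing. By scaling we may assume that $R=1$ at the time considered. Below, $o(1)$ denotes quantities which tend to zero uniformly with $W+Y$.

For $x,y\in S_t$ we have $\epsilon\le2W$. Thus $b(\epsilon)=b_0+o(1)W$ and
$$
q(\epsilon)\ge q_1:=sb_0/2+\gamma\Lambda(2W).
$$
Also $|1-\rho/r|\,|q(\epsilon)|\le C\epsilon\Lambda(\epsilon)\le CW^{1/2}$, so $G=b_0+O(W^{1/2})$ by \eqref{G}. By Lemma \ref{lem2.4} i), $\mu_t^g$ contributes $O(Y)$ to $R'$. This proves the first relation in \eqref{odes}.

Let $x_\pm\in S_t$ satisfy $x_+'=e^\lambda e_1$ and $x_-'=e_1$. For $y\in S_t$ put $l=\log\rho\in[0,\lambda]$. The factor $1-\rho/r$ in \eqref{G} is nonnegative at $x_+$ and nonpositive at $x_-$. Hence
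\begin{align*}
G(x_+,y)&\ge b_0-\tfrac12sb_0(\lambda+l)+q_1(\lambda-l)-o(1)W,\\
G(x_-,y)&\le b_0-\tfrac12sb_0\,l-q_1l+o(1)W,
\end{align*}
and the difference is at least $\gamma\Lambda(2W)\lambda-o(1)W$. For arbitrary $y$, Lemma \ref{lem2.4} i) and iii) give $|G(x_+,y)-G(x_-,y)|\le CW\Lambda(W)$. Integrating these bounds against $\mu_t^f$ and $\mu_t^g$, respectively, we get
\begin{equation}\label{lambda}
\lambda'\le-m\gamma\Lambda(2W)\lambda+o(1)W\Lambda(W).
\end{equation}

If $k<d$, let $x_1,x_2\in S_t$ realize the diameter $\eta$, with $x_1'$ and $x_2'$ positive multiples of $e_1$. Put $e=(x_1''-x_2'')/\eta$. For $y\in S_t$ the numbers $(x_1''-y'')\cdot e$ and $(y''-x_2'')\cdot e$ are nonnegative and add up to $\eta$. Moreover, $I\sigma_y(x_i)\ge b_0+q_1-o(1)$. By \eqref{vert} and Lemma \ref{lem2.4} iii),
$$
(R\eta)'\le-m(b_0+q_1)\eta+o(1)W\Lambda(W).
$$
Since $R'=-b_0+o(1)$ and $m=1-o(1)$, it follows that \eqref{lambda} also holds with $\eta$ in place of $\lambda$. Adding the two inequalities gives the second relation in \eqref{odes}.

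Finally, consider a trajectory with $0<r\le\theta R$. By Lemma \ref{lem2.4} i),
$$
-(\log r)'\le M(1-\theta)^{-s}+CY<-(\log R)'.
$$
So $\max\{R/r,1/\theta\}$ is non-increasing along every trajectory, and hence so is $Y$. The claim is proved. If $\epsilon_0$ is small, then by continuity it applies on all of $[0,T)$.

\emph{Step 2: there is no earlier blowup.} Suppose that the decreasing function $R$ has a positive limit at $T$. In this step $C$ may depend on the solution. We have
$$
\int|y'|^{-s}\,d\mu_t\le(1+Y)R^{-s}\le C .
$$
Put $N(t)=2+\|u(t)\|_{L_\infty}$. We use Lemma \ref{lem2.4} ii) and the inequality $\log\xi\le2\log N+2\xi^{1/2}/N$. Since $k-1-s\ge0$ and the supports are bounded,
$$
I\mu_t(x)\le C\log N+C\int_0^C\rho^{k-1-s}\Big(2+\frac\rho{|r-\rho|}\Big)^{1/2}d\rho\le C\log N .
$$
By \eqref{density} and Gronwall's inequality, $N$ is bounded on $[0,T)$. This contradicts the definition of $T$. Hence $R(t)\to0$ as $t\to T$.

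\emph{Step 3: conclusion.} The diameter of $S_t$ is at most $CR(t)$. Along a sequence of times tending to $T$, the sets $S_t$ therefore converge to a point, and i) follows.

By \eqref{odes}, $R^s$ is comparable to $T-t$, and so $W=O((T-t)^c)$. If $g=0$, then $Y=0$, and \eqref{odes} gives $R/L=1+O((T-t)^c)$. The center of mass is conserved. It satisfies $\bar x'=0$, and $|x''-\bar x''|\le R\eta$ on $S_t$. This proves the statement about the support. The weak convergence follows, since the uniform measure is the only rotation invariant probability measure on $\Sigma$.
\end{proof}

\section{Radially symmetric solutions when $\alpha\ge4-d$}

If $3-d\le\alpha<4-d$, then $k=d$ and the data in Theorem \ref{thm2.1} are radially symmetric. The next theorem shows that the upper bound on $\alpha$ cannot be relaxed. Its proof is a time-dependent version of the argument by which Dong classified similarity solutions in \cite{D1,D2}.

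\begin{theorem}[No radial concentration]\label{thm3.1}
Let $\alpha\in[4-d,2)$, and let $u_0\in L_p$, $p>p_*$, be a compactly supported, radially symmetric probability density. Then at the first blowup time $T$ the measure $\mu_T$ has no atoms.
\end{theorem}

For a radially symmetric $\mu$, let $\hat\mu$ be its push-forward by $x\mapsto|x|$. By \cite[Lemma 4.4]{D1},
$$
v[\mu](x)=-x\int_0^\infty H(|x|,\rho)\,d\hat\mu(\rho),\quad H(r,\rho)=r^{-s}\psi(\rho/r),
$$
where $\psi$ is continuous, positive and non-increasing on $[0,\infty)$, and $\psi(0)=1$. The following lemma is contained in \cite{D2}. We include a short proof.

\begin{lemma}\label{lem3.2}
If $\alpha\ge4-d$, then $H(\cdot,\rho)$ is non-increasing on $(0,\infty)$ and strictly decreasing on $(\rho,\infty)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the uniform probability measure on $\{|x|=\rho\}$. By the divergence theorem, $H(r,\rho)$ is $a/d$ times the average of $I\sigma$ over $B_r$. Since $s\le d-2$, the function $I\sigma$ is superharmonic, and it is not harmonic in $B_r$ when $r>\rho$. The assertion follows.
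\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.1}]
The flow has the form $X_t(x)=R_t(|x|)x/|x|$. Here $R_t(\rho)$ is positive for $t<T$, increasing in $\rho$ and decreasing in $t$, and $\hat\mu_T=R_T^\#\hat\mu_0$ with $R_T=\lim_{t\to T}R_t$. By symmetry, an atom of $\mu_T$ can only be at the origin. Suppose there is one. Since $\hat\mu_0$ has no atoms, there are $0<\rho_1<\rho_2$ such that $R_T(\rho_2)=0$ and $m:=\hat\mu_0([0,\rho_1])>0$. Write $r_i(t)=R_t(\rho_i)$. Then
$$
-s\le(r_i^s)'=-s\int\psi(\rho/r_i)\,d\hat\mu_t(\rho)\le-s\psi(1)m,
$$
and therefore
\begin{equation}\label{twosided}
s\psi(1)m\,(T-t)\le r_1^s\le r_2^s\le s(T-t).
\end{equation}
By Lemma \ref{lem3.2}, the ratio $r_2/r_1$ is non-decreasing, so it is at least $\lambda:=\rho_2/\rho_1$. The same lemma and the continuity of $\psi$ give
$$
\delta:=\min_{0\le\rho\le1}\big(H(1,\rho)-H(\lambda,\rho)\big)>0 .
$$
Keeping only the contribution of the mass in $\{|x|\le r_1\}$, we obtain
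$$
\Big(\log\frac{r_2}{r_1}\Big)'\ge\int\big(H(r_1,\rho)-H(\lambda r_1,\rho)\big)\,d\hat\mu_t(\rho)\ge\frac{m\delta}{r_1^s}\ge\frac{m\delta}{s(T-t)} .
$$
Hence $r_2/r_1\to\infty$, which contradicts \eqref{twosided}.
\end{proof}

\section{Lifespan and blowup rate when $\alpha<3-d$}

From now on $2-d<\alpha<3-d$, that is,
$$
d-1<s<d,\quad 0<a<1 .
$$
No symmetry is assumed.

\begin{theorem}[Type I bound]\label{thm4.1}
Let $(\mu_t)_{0\le t<T}$ be a regular solution. For every $t<T$ and every measure $0\le\nu\le\mu_t$,
\begin{equation}\label{typeI}
E(\nu)\le\frac{C\nu(\bR^d)}{T-t}.
\end{equation}
In particular, $\mu_t(B_r(x))\le Cr^s/(T-t)$ for all $x\in\bR^d$ and $r>0$.
\end{theorem}

At $t=0$ the theorem says that the lifespan is at most $Cr^s/\mu_0(B_r(x))$ for every ball, however the rest of the mass is placed.

For a Lipschitz vector field $\xi$ on $\bR^d$ and a measure $\nu$ with $E(\nu)<\infty$, put
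$$
\cB(\xi,\nu)=-s\iint\frac{(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^{s+2}}\,d\nu(x)\,d\nu(y).
$$
This is the time derivative of $E(\nu)$ when $\nu$ is transported by $\xi$. The theorem reduces to the following inequality.

\begin{lemma}\label{lem4.2}
Let $\mu$ be a compactly supported finite positive measure with $I\mu$ bounded, and let $0\le\nu\le\mu$, $\nu\ne0$. Then
$$
\cB(v[\mu],\nu)\ge cE(\nu)^2/\nu(\bR^d).
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm4.1}]
We may assume $\nu\neq0$. For $\tau\in[t,T)$ let $\nu_\tau=(X_\tau\circ X_t^{-1})^\#\nu\le\mu_\tau$. The flow is bi-Lipschitz, so $E(\nu_\tau)$ is finite and locally Lipschitz in $\tau$, with derivative $\cB(v[\mu_\tau],\nu_\tau)$. By Lemma \ref{lem4.2}, the positive function $1/E(\nu_\tau)$ has derivative at most $-c/\nu(\bR^d)$ on $[t,T)$. This gives \eqref{typeI}. If $\nu$ is the restriction of $\mu_t$ to $B_r(x)$, then $E(\nu)\ge(2r)^{-s}\nu(\bR^d)^2$, and the last assertion follows.
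\end{proof}

It remains to prove Lemma \ref{lem4.2}. Let $\nu$ be a compactly supported positive measure with $E(\nu)<\infty$. We denote points of $\bR^{d+1}_+$ by $Z=(x,h)$, $h>0$, and identify $z\in\bR^d$ with $(z,0)$. As in \cite{CS}, the function
$$
F(Z)=\int|Z-z|^{-s}\,d\nu(z)
$$
satisfies $\Div(h^{1-a}\nabla F)=0$ in $\bR^{d+1}_+$, and
\begin{equation}\label{Fh}
-h^{1-a}F_h=s\int\frac{h^{2-a}}{|Z-z|^{s+2}}\,d\nu(z)\longrightarrow\kappa\nu\quad\text{as }h\to0,
\end{equation}
where $\kappa=s\int_{\bR^d}(1+|x|^2)^{-(s+2)/2}\,dx$. The next identity is standard; compare \cite{Du,Se}.

\begin{lemma}\label{lem4.3}
We have $h^{1-a}|\nabla F|^2\in L_1(\bR^{d+1}_+)$. Let $\xi$ be a Lipschitz vector field on the closed half space whose last component $\xi^h$ vanishes on $\{h=0\}$. Then
\begin{multline}\label{stress}
\frac\kappa2\,\cB(\xi(\cdot,0),\nu)\\
=\int h^{1-a}\Big[\nabla F\cdot(\nabla\xi)\nabla F-\frac12|\nabla F|^2\Big(\Div\xi+(1-a)\frac{\xi^h}h\Big)\Big]\,dZ .
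\end{multline}
\end{lemma}

\begin{proof}
First let $\nu$ have a smooth density. Then $\nabla_xF$ and $h^{1-a}F_h$ are continuous up to $\{h=0\}$, and $|\nabla F|=O(|Z|^{-s-1})$ at infinity. Integration by parts gives $\int h^{1-a}|\nabla F|^2=\kappa E(\nu)$. The integrand in \eqref{stress} is the divergence of
$$
h^{1-a}\Big((\xi\cdot\nabla F)\nabla F-\frac12|\nabla F|^2\xi\Big).
$$
The flux through a half sphere of large radius $\rho$ is $O(\rho^{-s})$. On a horizontal plane at small height $h$, the terms containing $\xi^h$ are $O(h^a)$. By \eqref{Fh}, the remaining boundary term tends to $\kappa\int\xi\cdot\nabla_xF\,d\nu$. After symmetrization this is the left-hand side of \eqref{stress}.

In general we mollify $\nu$, which amounts to mollifying $F$ in $x$. The mollifications of $|x|^{-s}$ are bounded by $C|x|^{-s}$, so the energies stay bounded. By Fatou's lemma $\nabla F\in L_2(h^{1-a}dZ)$, and hence the mollified gradients converge in this space. The kernel of $\cB$ is continuous off the diagonal and bounded by a multiple of $|x-y|^{-s}$. So the left-hand side converges by dominated convergence.
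\end{proof}

Let $\cC_r(x)=B_r(x)\times(0,r)$, and define
$$
\Theta(x,r)=\frac{\nu(B_r(x))}{r^s},\quad
J(x,r)=\frac1{r^{s+2}}\inf_\Pi\int_{B_r(x)}\dist(z,\Pi)^2\,d\nu(z),
$$
where $\Pi$ ranges over the affine hyperplanes of $\bR^d$. Then
\begin{equation}\label{Jprop}
J\le\Theta,\quad\text{and}\quad J(z,r)\le2^{s+2}J(x,2r)\ \text{ if }|x-z|<r .
\end{equation}

\begin{lemma}\label{lem4.4}
For every $x_0\in\bR^d$ and $r>0$,
$$
\int_{\cC_{2r}(x_0)}h^{1-a}\Big(|\nabla_xF|^2+\frac{h^2}{r^2}F_h^2\Big)\,dZ
\ge c\int_{B_{r/2}(x_0)}\int_0^{r/2}\Theta(z,h)\,\frac{dh}h\,d\nu(z).
$$
\end{lemma}

\begin{proof}
Choose a smooth cutoff $0\le\chi\le1$ which equals $1$ on $\cC_r(x_0)$ and vanishes outside $\cC_{2r}(x_0)$, with $|\nabla\chi|\le C/r$ and $\chi_h=0$ for $h<r$. Apply \eqref{stress} to $\xi=(0,h\chi)$. The left-hand side vanishes, and we obtain
\begin{multline*}
a\int h^{1-a}\chi F_h^2\,dZ=\int h^{1-a}\Big[(2-a)\chi|\nabla_xF|^2-2hF_h\nabla_x\chi\cdot\nabla_xF\\
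+h\chi_h\big(|\nabla_xF|^2-F_h^2\big)\Big]\,dZ .
\end{multline*}
Thus $\int_{\cC_r(x_0)}h^{1-a}F_h^2$ is at most $C$ times the left-hand side of the asserted inequality. By \eqref{Fh}, $-F_h(x,h)\ge ch^{-s-1}\nu(B_{2h}(x))$. Hence
$$
F_h(x,h)^2\ge ch^{-2s-2}\int_{B_h(x)}\nu(B_h(z))\,d\nu(z).
$$
For $h<r/2$, integration in $x$ gives
$$
\int_{B_r(x_0)}h^{1-a}F_h^2\,dx\ge\frac ch\int_{B_{r/2}(x_0)}\Theta(z,h)\,d\nu(z).
$$
Integrating in $h$ completes the proof.
\end{proof}

The next lemma is where the condition $s>d-1$ enters in an essential way.

\begin{lemma}\label{lem4.5}
We have
$$
E(\nu)\le C\int\int_0^\infty J(z,r)\,\frac{dr}r\,d\nu(z).
$$
\end{lemma}

\begin{proof}
Put $N(r)=\int\nu(B_r(z))\,d\nu(z)$, so that $E(\nu)=s\int_0^\infty N(r)r^{-s-1}\,dr$. Fix $\epsilon\in(0,1)$ and a ball $B=B_r(x)$. Let $B'$ be the set of points of $B$ within distance $\epsilon r$ of a hyperplane which attains the infimum in $J(x,r)$. Then $\nu(B\setminus B')\le\epsilon^{-2}r^sJ(x,r)$. The set $B'$ can be divided into at most $C\epsilon^{1-d}$ pieces of diameter less than $\epsilon r$. By the Cauchy--Schwarz inequality and \eqref{Jprop},
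\begin{align*}
\nu(B)^2&\le\nu(B')^2+2\nu(B)\nu(B\setminus B')\\
&\le C\int_B\Big(\epsilon^{1-d}\nu(B_{\epsilon r}(z))+\epsilon^{-2}r^sJ(z,2r)\Big)\,d\nu(z).
\end{align*}
We integrate in $x$ and use $\int\nu(B_r(x))^2\,dx\ge cr^dN(r)$ to get
$$
N(r)\le C\epsilon^{1-d}N(\epsilon r)+C\epsilon^{-2}r^s\int J(z,2r)\,d\nu(z).
$$
Multiplying by $r^{-s-1}$ and integrating in $r$, we find
$$
E(\nu)\le C\epsilon^{s+1-d}E(\nu)+C\epsilon^{-2}\int\int_0^\infty J(z,r)\,\frac{dr}r\,d\nu(z).
$$
Since $s>d-1$ and $E(\nu)<\infty$, the first term can be absorbed when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem4.2}]
We extend the velocity to the half space by
$$
\xi(Z)=-\int\frac{Z-z}{|Z-z|^s}\,d\mu(z),
$$
and put $P(Z)=\int|Z-z|^{-s}\,d\mu(z)\le I\mu(x)$. Then $\xi^h=-hP$ and
$$
\nabla\xi=-P\,\mathrm{Id}+s\int\frac{(Z-z)\otimes(Z-z)}{|Z-z|^{s+2}}\,d\mu(z).
$$
So $\xi$ is Lipschitz, its boundary value is $(v[\mu],0)$, and
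$$
\Div\xi+(1-a)\xi^h/h=\big(-(d+1)+s-(1-a)\big)P=-2P .
$$
The terms containing $P$ in \eqref{stress} cancel, and we arrive at
\begin{equation}\label{monotone}
\cB(v[\mu],\nu)=\frac{2s}\kappa\int h^{1-a}\int\frac{\big((Z-z)\cdot\nabla F(Z)\big)^2}{|Z-z|^{s+2}}\,d\mu(z)\,dZ .
\end{equation}
The integrand is nonnegative, so for a lower bound we may replace $\mu$ by $\nu$.

If $z\in B_r(x_0)$ and $Z\in\cC_{2r}(x_0)$, then $r\ge|Z-z|/4$. For fixed $z$ and $Z$, the integral of $r^{-s-d-3}$ over all such $(x_0,r)$ is therefore at most $C|Z-z|^{-s-2}$. Hence
\begin{equation}\label{scales}
\cB(v[\mu],\nu)\ge c\int_0^\infty\int_{\bR^d}\int_{\cC_{2r}(x_0)}h^{1-a}Q(Z;x_0,r)\,dZ\,\frac{dx_0\,dr}{r^{d+1}},
\end{equation}
where
$$
Q(Z;x_0,r)=\frac1{r^{s+2}}\int_{B_r(x_0)}\big((x-z)\cdot\nabla_xF(Z)+hF_h(Z)\big)^2\,d\nu(z).
$$
Write $J$ and $\Theta$ for their values at $(x_0,r)$. The expression being squared is affine in $z$, so $Q\ge J|\nabla_xF|^2$. Since $|x-z|\le3r$, we also have
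$$
\Theta\,\frac{h^2}{r^2}F_h^2\le2Q+18\,\Theta|\nabla_xF|^2 .
$$
If $\Theta>0$, multiplying by $J/\Theta\le1$ gives $Jh^2r^{-2}F_h^2\le20Q$. In all cases,
$$
Q\ge cJ(x_0,r)\Big(|\nabla_xF|^2+\frac{h^2}{r^2}F_h^2\Big).
$$
We insert this in \eqref{scales} and apply Lemma \ref{lem4.4}. For $z\in B_{r/2}(x_0)$ we have $J(x_0,r)\ge cJ(z,r/2)$ by \eqref{Jprop}. After integrating in $x_0$ and replacing $r/2$ by $r$, we obtain
\begin{align*}
\cB(v[\mu],\nu)&\ge c\int\int_0^\infty J(z,r)\int_0^r\Theta(z,h)\,\frac{dh}h\,\frac{dr}r\,d\nu(z)\\
&\ge\frac c2\int\Big(\int_0^\infty J(z,r)\,\frac{dr}r\Big)^2d\nu(z),
\end{align*}
where the last step uses $\Theta\ge J$. The Cauchy--Schwarz inequality and Lemma \ref{lem4.5} now prove the lemma.
\end{proof}

\section{Similarity solutions and mass concentration when $\alpha<3-d$}

Recall that $0<a<1$. The Riesz potential $I$ of $(R^2-|x|^2)_+^{-a/2}$ equals a constant independent of $R$ on $\overline{B_R}$, and is smaller outside \cite[Chapter II]{La}. We put
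$$
U_R(x)=c_*(R^2-|x|^2)_+^{-a/2},
$$
with $c_*$ chosen so that $IU_R=\Lambda_*:=d/(as)$ on $\overline{B_R}$. By radial symmetry, $v[U_R]=-x/s$ on $\overline{B_R}$. Thus
\begin{equation}\label{explicit}
u(t,x)=(T-t)^{-d/s}\,U_R\Big(\frac{x-x_*}{(T-t)^{1/s}}\Big)
\end{equation}
is a first-kind similarity solution. Its mass is proportional to $R^s$, and we write $U^m$ for the profile of mass $m$.

\begin{theorem}[Uniqueness of the concentration profile]\label{thm5.1}
Let $2-d<\alpha<3-d$, and let $(\mu_t)_{0\le t<T}$ be a regular solution with $\mu_T(\{x_*\})=m>0$.

i) As $t\to T$, the push-forward of $\mu_t$ by $x\mapsto(x-x_*)/(T-t)^{1/s}$ converges to $U^m$ against compactly supported continuous functions.

ii) If $m=1$, then $\mu_t$ is the similarity solution \eqref{explicit} of unit mass for all $t\in[0,T)$.
\end{theorem}

Together with Theorem \ref{thm2.1}, this gives the result announced in the Introduction.

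\begin{theorem}[Threshold for total collapse]\label{thm5.2}
Let $d\ge2$ and $2-d<\alpha<2$. The following are equivalent.

i) For some probability density $u_0\in C_c^\infty(\bR^d)$, the solution converges to a single Dirac mass at its first blowup time.

ii) The same holds for some compactly supported probability density $u_0\in L_p(\bR^d)$ with $p>p_*$.

iii) $\alpha\ge3-d$.
\end{theorem}

\begin{proof}
Theorem \ref{thm2.1} with $g=0$ and a smooth $f$ shows that iii) implies i), and i) implies ii). If $\alpha<3-d$ and ii) holds, then $u_0$ is of the form \eqref{explicit} by Theorem \ref{thm5.1} ii). But $U_R\notin L_p$ for $p\ge2/a$, and $p_*=d/a\ge2/a$.
\end{proof}

We shall use the following facts from potential theory. A property holds \emph{quasi-everywhere} (q.e.) if it fails only on a set which is null for every positive measure of finite energy $E$.

(P1) On signed measures $\sigma$ with $E(|\sigma|)<\infty$, the quadratic form $E$ is positive definite \cite[Chapter I]{La}. In particular, by the Cauchy--Schwarz inequality, the potential of a measure of finite energy is finite q.e.

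(P2) A Borel set of Hausdorff dimension less than $s$ is null for every positive measure of finite energy \cite[Chapter 8]{Ma}.

(P3) Let $S$ be compact and let $\theta$ be a finite positive measure with bounded potential. Since $a<2$, there is a positive measure $\theta'$ on $S$, the balayage of $\theta$, such that $I\theta'\le I\theta$ everywhere and $I\theta'=I\theta$ q.e. on $S$ \cite[Chapter IV]{La}.

We also need an elementary estimate. Suppose that $\mu(B_r(x))\le C_0r^s$ for all balls. Then $\int_{B_\rho(x)}|x-y|^{1-s}\,d\mu(y)\le CC_0\rho$. Since $s>1$, splitting the integral at the best radius $\rho$ gives
\begin{equation}\label{interp}
\int|x-y|^{1-s}\,d\mu(y)\le CC_0^{1-1/s}\mu(\bR^d)^{1/s}.
\end{equation}
In particular, $v[\mu]$ is bounded and continuous if $\mu$ is finite.

\begin{lemma}\label{lem5.3}
Let $\mu\ne0$ be a positive measure with compact support $S$, such that $E(\mu)<\infty$ and $\mu(B_r(x))\le C_0r^s$ for all balls. If $v[\mu](x)=-x/s$ on $S$, then $\mu=U_R$ for some $R>0$.
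\end{lemma}

\begin{proof}
\emph{Step 1: $I\mu=\Lambda_*$ q.e. on $S$.} We first show that $v=v[\mu]$ is differentiable at every $x$ with $I\mu(x)<\infty$, with derivative $-D^2K*\mu(x)$. Let $|y-x|=\delta$, and split the Taylor remainder according to the position of the source point $z$. The region $|z-x|\ge2\delta$ contributes at most
$$
C\delta\int_{|z-x|\ge2\delta}\frac\delta{|z-x|}\,|z-x|^{-s}\,d\mu(z)=o(\delta)
$$
by dominated convergence. Next, $\int_{B_{2\delta}(x)}|z-x|^{-s}\,d\mu(z)\to0$, and so $\mu(B_{2\delta}(x))=o(\delta^s)$. By \eqref{interp}, applied to the restriction of $\mu$ to $B_{2\delta}(x)$, this ball also contributes $o(\delta)$.

Let $S'$ be the set of $x\in S$ with $I\mu(x)<\infty$ and $\nabla v(x)\ne-\mathrm{Id}/s$. The field $v(y)+y/s$ vanishes on $S$. So for each $x\in S'$ there is a unit vector $e$ with $e\cdot(y-x)=o(|y-x|)$ as $y\to x$ in $S$. Therefore $S'$ is covered by the countably many sets
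$$
\{x\in S:\ |e\cdot(y-x)|\le|y-x|/2\ \text{ for all }y\in S\cap B_{1/j}(x)\},
$$
where $j\ge1$ and $e$ ranges over a countable dense set of directions. On each of these sets the projection to $e^\perp$ is locally bi-Lipschitz. Hence $S'$ has dimension at most $d-1<s$. By (P1) and (P2), $\nabla v=-\mathrm{Id}/s$ q.e. on $S$, and taking the trace gives $I\mu=\Lambda_*$ q.e. on $S$.

\emph{Step 2: the support is a ball.} Let $R=\max_S|x|>0$, and choose $x_0\in S$ with $|x_0|=R$. The function $\ell(y)=R^2-x_0\cdot y$ is nonnegative on $\overline{B_R}$ and vanishes there only at $x_0$. The identity $I(y\mu)(x)=xI\mu(x)+v[\mu](x)$ holds wherever $I\mu$ is finite, and likewise for $U_R$. By Step 1,
\begin{equation}\label{moment}
I(\ell\mu)=I(\ell U_R)\quad\text{q.e. on }S .
\end{equation}
Suppose that $S\ne\overline{B_R}$. Choose an open ball $D$ whose closure lies in $B_R\setminus S$, and a nonzero $\varphi\in C_c^\infty(D)$ with $\varphi\ge0$. The function $g=(-\Delta)^{a/2}\varphi$ is continuous, is $O(|y|^{-d-a})$ at infinity, and is strictly negative outside $D$. Its potential $Ig$ is a multiple of $\varphi$, so $Ig=0$ on $S$. Next, the function
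$$
\bar U=\frac1R\int_R^{2R}U_\rho\,d\rho
$$
is bounded and compactly supported, and $I\bar U=\Lambda_*$ on $\overline{B_R}$. Since $\ell U_R$ has a positive lower bound on $D$, we can choose first $\delta>0$ and then $\epsilon>0$ so small that
$$
\theta:=\ell U_R-\delta g-\epsilon\bar U\ge0\quad\text{in }\bR^d .
$$
This function is integrable and has a bounded potential. By \eqref{moment} and Step 1, $I\theta=I((\ell-\epsilon)\mu)$ q.e. on $S$. Let $\theta'$ be the balayage of $\theta$ onto $S$. It has finite energy. The signed measure $(\ell-\epsilon)\mu-\theta'$ is carried by $S$, and its potential vanishes q.e. on $S$. So it has zero energy, and (P1) gives
$$
(\ell-\epsilon)\mu=\theta'\ge0 .
$$
This is impossible, because $\ell(x_0)=0$ and $x_0\in\supp\mu$.

Thus $S=\overline{B_R}$. By Step 1, $\mu-U_R$ has zero energy, and so $\mu=U_R$.
\end{proof}

In similarity variables, \eqref{Agg} is the gradient flow of
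$$
\cF(\mu)=\frac12\iint K(x-y)\,d\mu(x)\,d\mu(y)-\frac1{2s}\int|x|^2\,d\mu(x).
$$
The flow decreases $\cF$, whereas the profile $U^m$ maximizes it. The latter fact is known (see \cite{CSh}), and we recall its proof.

\begin{lemma}\label{lem5.4}
If $\mu$ is a compactly supported positive measure of mass $m$ with $E(\mu)<\infty$, then $\cF(\mu)\le\cF(U^m)$, with equality only for $\mu=U^m$.
\end{lemma}

\begin{proof}
Put $\sigma=\mu-U^m$ and $\Phi=K*U^m-|x|^2/(2s)$. Then
$$
\cF(\mu)-\cF(U^m)=\int\Phi\,d\sigma+\frac12\iint K(x-y)\,d\sigma(x)\,d\sigma(y).
$$
The function $\Phi$ is radial, and $\Delta\Phi=aIU^m-d/s$ is nonpositive and vanishes on the support of $U^m$. So $\Phi$ equals its maximum on that support, and the first term is nonpositive. Since $\sigma$ has zero mass and $\alpha<2$, the second term equals $-c\int|\xi|^{-d-\alpha}|\widehat\sigma(\xi)|^2\,d\xi$, where $\widehat\sigma$ is the Fourier transform. This is negative unless $\sigma=0$.
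\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5.1}]
By Theorem \ref{thm4.1} and \eqref{interp}, $|v[\mu_t]|\le C(T-t)^{1/s-1}$. Hence $X_T=\lim_{t\to T}X_t$ exists, $\mu_T=X_T^\#\mu_0$, and
\begin{equation}\label{tight}
|X_t-X_T|\le L(T-t)^{1/s}
\end{equation}
for some $L=L(d,\alpha)$. The set $\Omega=X_T^{-1}(\{x_*\})$ has $\mu_0(\Omega)=m$. Put $\tau=-\log(T-t)$, and let $\nu_\tau$ and $\eta_\tau$ be the push-forwards by $(X_t-x_*)/(T-t)^{1/s}$ of the restrictions of $\mu_0$ to $\Omega$ and to its complement, respectively. Both are transported by the field
$$
y/s+v[\nu_\tau](y)+v[\eta_\tau](y).
$$

By Theorem \ref{thm4.1} and \eqref{tight}, for some $C_0=C_0(d,\alpha)$ all $\nu_\tau$ belong to the set $\cK$ of positive measures $\nu$ of mass $m$ on $\overline{B_L}$ such that
$$
E(\nu)\le C_0,\quad \nu(B_r(x))\le C_0r^s\ \text{ for all balls}.
$$
The set $\cK$ is weakly compact, by lower semicontinuity. The bound on balls makes the singularities of $K$ and $\nabla K$ uniformly integrable against the measures in $\cK$. Hence $\cF$ and
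$$
\cD(\nu)=\int|y/s+v[\nu](y)|^2\,d\nu(y)
$$
are weakly continuous on $\cK$. By Lemma \ref{lem5.3}, $\cD$ can vanish on $\cK$ only at $U^m$.

The measures $\eta_\tau$ satisfy the same bound on balls and have mass at most one. Every trajectory starting outside $\Omega$ tends to infinity in the new variables, so $\eta_\tau(B_\rho)\to0$ for each $\rho$. We apply \eqref{interp} to the restriction of $\eta_\tau$ to $B_\rho$, and bound the velocity generated on $\overline{B_L}$ by the rest by $(\rho-L)^{1-s}$. Letting $\tau\to\infty$ and then $\rho\to\infty$, we get
$$
e(\tau):=\max_{\overline{B_L}}|v[\eta_\tau]|\to0 .
$$
Differentiation along the flow gives
\begin{align}
\frac d{d\tau}\cF(\nu_\tau)&=-\cD(\nu_\tau)-\int\big(y/s+v[\nu_\tau]\big)\cdot v[\eta_\tau]\,d\nu_\tau\notag\\
&\le-\frac12\cD(\nu_\tau)+\frac12e(\tau)^2.\label{dissip}
\end{align}

Fix $\epsilon>0$. On the compact set $\cK_\epsilon=\{\nu\in\cK:\cF(\nu)\le\cF(U^m)-\epsilon\}$ we have $\cD\ge\delta$ for some $\delta>0$. Choose $\tau_0$ such that $e(\tau)^2\le\delta/2$ for $\tau\ge\tau_0$. Suppose that $\nu_\tau\in\cK_\epsilon$ for some $\tau\ge\tau_0$. By \eqref{dissip}, the solution then stays in $\cK_\epsilon$, and $\cF(\nu_\tau)$ decreases at rate at least $\delta/4$ forever. This is impossible, because $\cF$ is bounded on $\cK$. Together with Lemma \ref{lem5.4}, this shows that $\cF(\nu_\tau)\to\cF(U^m)$, and that $U^m$ is the only limit point of $\nu_\tau$. Since $\eta_\tau(B_\rho)\to0$ for each $\rho$, assertion i) follows.

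If $m=1$, then $\eta_\tau=0$. By \eqref{dissip}, $\cF(\nu_\tau)$ is non-increasing, while it converges to the maximal value $\cF(U^1)$. So it equals this value for all $\tau$, and Lemma \ref{lem5.4} gives $\nu_\tau=U^1$ for all $\tau$. This proves ii).
\end{proof}

\begin{remark}
Reversing time turns \eqref{Agg} into the repulsive equation with $v=\nabla K*u$. Theorem \ref{thm4.1} then becomes a smoothing estimate whose constant does not depend on the data. Theorems \ref{thm2.1} and \ref{thm5.1} show that, under the repulsive flow, a Dirac mass has exactly one regular evolution if $2-d<\alpha<3-d$, and infinitely many smooth ones if $3-d\le\alpha<2$.
\end{remark}

\end{document}
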